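\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Blowup criterion for ideal MHD]{On the blowup criterion for the ideal MHD equations in terms of the velocity gradient}
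\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The blowup criterion of Caflisch, Klapper and Steele for the ideal incompressible MHD equations involves both the vorticity and the current. It leaves open whether the current can become singular while the velocity remains Lipschitz. In this paper, we show that this cannot happen: a smooth solution on $\T^3$ or $\R^3$ extends beyond time $T$ if $\int_0^T\|\na u\|_{L^\infty}dt<\infty$. No assumption is made on the magnetic field. Earlier criteria involving only the velocity need either dissipation or one more derivative of $u$. Our approach resembles the local analysis along bicharacteristics that Chen and Hou used for singular Euler flows of low regularity. Paired with transported covectors, the vorticity and the current solve a wave equation along each field line. This allows us to bound the current by the velocity, and to control the growth of short waves without a sharp bound on $\|\na B\|_{L^\infty}$.
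\end{abstract}

\maketitle

\section{Introduction}

Identifying the quantities that must diverge at a singularity is a basic problem for incompressible fluids. For the 3D Euler equations, the answer is the Beale--Kato--Majda criterion \cite{BKM}, and singular solutions are now known from $C^{1,\alpha}$ data \cite{Elg} and from smooth data \cite{ABC}. For ideal magnetohydrodynamics (MHD), the corresponding criterion \cite{CKS} requires control of both the vorticity and the current. It therefore allows a purely magnetic singularity, in which a regular flow squeezes the magnetic field into a current sheet in finite time. Such scenarios have been studied in particular planar geometries in \cite{Kla,CM}. In this paper, we exclude them in general.

A related analysis appears in the work of Chen and Hou \cite{CH}, which builds on \cite{VV,LVV}. In these papers, the vorticity of an Euler flow is measured by its pairing with the covectors of the bicharacteristics-amplitude system. This ties blowup to the growth of short waves. The observation of \cite{CH} is that the analysis is local along a trajectory. It can thus be applied to flows of low regularity, after localizing away from the set where the flow degenerates. Our analysis is also local, with field lines in place of trajectories, but runs in the opposite direction: we show that short waves cannot grow quickly, and we deduce regularity.

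The ideal incompressible MHD equations read
\begin{equation}\label{eq:mhd}
\pa_t u+u\cdot\na u+\na p=B\cdot\na B,\qquad \pa_tB+u\cdot\na B=B\cdot\na u,\qquad \dv u=\dv B=0 .
\end{equation}
Here $u$ is the velocity, $B$ is the magnetic field and $p$ is the total pressure. The vorticity and the current are $\omega=\curl u$ and $j=\curl B$. The domain $D$ is $\T^3=(\R/2\pi\mathbb Z)^3$ or $\R^3$. A solution is \emph{smooth} on $[0,T)$ if $u,B\in C^1([0,T);H^k(D))$ for all $k$. Smooth solutions exist locally in time, conserve $\|u\|_{L^2}^2+\|B\|_{L^2}^2$, and can be continued as long as their $H^3$ norm is bounded \cite{Sch,CKS}.

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $(u,B)$ be a smooth solution of \eqref{eq:mhd} on $D\times[0,T)$ with $T<\infty$. If
\begin{equation}\label{eq:crit}
\int_0^T\|\na u(t)\|_{L^\infty}\,dt<\infty ,
\end{equation}
then $(u,B)$ extends to a smooth solution on $[0,T')$ for some $T'>T$.
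\end{thm}

Condition \eqref{eq:crit} is also necessary for continuation, and it is invariant under the scalings of \eqref{eq:mhd}. The field $B$ may be large and may vanish on an arbitrary set. Solutions independent of $x_3$ are included, so the theorem holds on $\T^2$ as well. To our knowledge, it is new even in that case.

\begin{remark}
We do not prove that $\na u$ can be replaced by $\omega$ in \eqref{eq:crit}. Our argument uses that the flow map is bi-Lipschitz up to time $T$.
\end{remark}

\subsection{Comparison with earlier criteria}

Caflisch, Klapper and Steele \cite{CKS} proved continuation under the condition $\int_0^T(\|\omega\|_{L^\infty}+\|j\|_{L^\infty})dt<\infty$. Cannone, Chen and Miao \cite{CCM} weakened it to a Besov condition, still on both $\omega$ and $j$. Criteria on the velocity alone are known in the presence of viscosity and resistivity \cite{HX}, of resistivity alone \cite{LZ}, and of viscosity alone \cite{FO}. These proofs use parabolic smoothing.

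For the ideal equations, the closest results that we know are those of Cobb and Fanelli. In \cite{CF2}, they obtained a criterion involving only one of $\omega\pm j$. In \cite{CF1}, they obtained a criterion on the velocity alone, which requires $\na^2u\in L^1_tL^\infty_x$. Theorem \ref{thm:main} gains a full derivative and reaches the scaling of \cite{BKM}.

The extra derivative has a natural source. The Cauchy formula expresses $B$ through the gradient of the flow map, so $\na B$ involves its second derivatives, which \eqref{eq:crit} does not control. A direct estimate of the current fails as well. Let $K$ be the logarithm of the $H^3$ norm and $M=\|\omega\|_{L^\infty}+\|j\|_{L^\infty}$. The standard estimates give $M'\les\|\na u\|_{L^\infty}KM$ and $K'\les KM$. These inequalities allow blowup even when $\na u$ is bounded.

\subsection{Main ideas in the analysis}

We cut the time axis into intervals $I$ on which $\int_I\|\na u\|_{L^\infty}dt\les(K\log K)^{-1}$. We show that a suitable $H^3$ energy grows by at most a constant factor on each of them. An Osgood argument then concludes the proof.

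\medskip\noindent{\bf Observing the current.}
Along a field line, the pairings of $\omega$ and $j$ with transported covectors solve a 1D wave equation. A wave whose velocity is small throughout $I$ must be nearly static. Hence the current is nearly invariant under the flow of $B$.

\medskip\noindent{\bf Localization near a field line.}
By the frozen-in law, the flow of $B$ has gradient close to the identity. We prove that this, together with the invariance of the current, gives
\[
\|\na B\|_{\BMO}\le|I|^{-1},\qquad |j\times B|\les|I|^{-1}|B| .
\]
We work on balls of radius $|I|\,|B|$, which stay away from the nulls of $B$.

\medskip\noindent{\bf Stability of short waves.}
The bound on $\|\na B\|_{L^\infty}$ that follows is too large by a factor $K$. However, in Lagrangian variables the highest derivatives feel $\na B$ only through the current. The current perpendicular to $B$ is bounded, and the parallel current is handled by the div-curl lemma. The energy that we use is a version of the classical one in \cite{BFKK}. The different roles of the two components of the current are well known in the theory of ballooning modes; see \cite{DG}, and \cite{FV} for WKB methods in MHD.

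\medskip
The paper is organized as follows. In Section \ref{sec:lag}, we derive the equations along the bicharacteristics. In Section \ref{sec:main}, we state two properties of the solution on short intervals and prove Theorem \ref{thm:main}. These properties are established in Sections \ref{sec:current} and \ref{sec:linear}. The Appendix contains the functional inequalities.

\section{The bicharacteristics and the amplitude system}\label{sec:lag}

\paragraph{\bf Notations}
We write $(\na f)_{ik}=\pa_kf_i$. The $L^2$ norm and inner product are $\|\cdot\|$ and $\la\cdot,\cdot\ra$, and $\|\cdot\|_q$ is the $L^q$ norm. We denote by $\PP$ the Leray projector, and write $f\equiv g$ if $\PP f=\PP g$. The ball with center $x$ and radius $R$ is $Q(x,R)$, and $(f)_Q$ is the mean of $f$ over $Q$. Functions on $\T^3$ are regarded as periodic functions on $\R^3$, and the $\BMO$ seminorm is taken over all balls. The constants in $\les$ and $O(\cdot)$, and those denoted by $C$, are absolute. For functions, $O(\cdot)$ is meant pointwise.

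\subsection{Lagrangian formulation}

Let $\Phi$ be the flow map of $u$, and let $B_0=B(0)$. Denote
\[
F=\na\Phi,\quad \Lambda=F^TF,\quad U=u\circ\Phi,\quad b=B\circ\Phi,\quad m=F^TU,\quad n=F^Tb .
\]
Then $\det F=1$, and the frozen-in law gives $b=FB_0=B_0\cdot\na\Phi$. The Lie derivatives along $B_0$ of vectors and of covectors are
\[
LW=B_0\cdot\na W-W\cdot\na B_0,\qquad \cL N=B_0\cdot\na N+(\na B_0)^TN .
\]
They satisfy $\la\cL N,W\ra=-\la N,LW\ra$ and $\curl\cL=L\curl$. The operator $L$ preserves divergence-free fields, and $\cL$ preserves gradients. If $g_s$ is the flow of $B_0$, then $e^{sL}W=(\na g_s)^{-1}W\circ g_s$.

Since $B_0\cdot\na F=\na b-F\na B_0$, for any $W$ we have
\begin{equation}\label{eq:lie}
\cL(F^TW)=F^T(B_0\cdot\na W)+(\na b)^TW .
\end{equation}
Equations \eqref{eq:mhd} become $U_t=B_0\cdot\na b-(\na p)\circ\Phi$ and $b_t=B_0\cdot\na U$. Using \eqref{eq:lie}, $F_t=\na U$ and $(\na U)^Tb\equiv-(\na b)^TU$, we obtain
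\begin{equation}\label{eq:mn}
m_t\equiv\cL n,\qquad n_t\equiv\cL m-2(\na b)^TU .
\end{equation}
Define $\Omega=\curl m=F^{-1}\omega\circ\Phi$ and $J=\curl n=F^{-1}j\circ\Phi$. The curl of \eqref{eq:mn} is
\begin{equation}\label{eq:wave}
\Omega_t=LJ,\qquad J_t=L\Omega-2\sum_k\na U_k\times\na b_k .
\end{equation}
This is the Lagrangian form of the classical equations for $\omega\pm j$. The covector equation $\dot\xi=-(\na u)^T\xi$ has the solution $\xi_t=F^{-T}\xi_0$, so that $\Omega\cdot\xi_0=\omega\cdot\xi_t$ and $J\cdot\xi_0=j\cdot\xi_t$. When $B=0$, \eqref{eq:wave} is the conservation of $\omega\cdot\xi_t$ used in \cite{VV,CH}.

\subsection{The amplitude system}

Take $W=Fv$ in \eqref{eq:lie}, and use $(\na B-(\na B)^T)w=j\times w$ and $F^T(FJ\times Fv)=J\times v$. We get
\begin{equation}\label{eq:cancel}
\cL(\Lambda v)-2(\na b)^TFv=\Lambda Lv+J\times v .
\end{equation}
The symmetric part of $\na B$ has cancelled. For this reason, the highest derivatives of $(m,n)$ will solve the linear system
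\begin{equation}\label{eq:amp}
(\Lambda v)_t\equiv\cL N+f,\qquad N_t\equiv\Lambda Lv+J\times v+g,\qquad \dv v=0 ,
\end{equation}
with forcing terms $f,g$. It plays the role of the amplitude equation.

\begin{remark}
The following formal argument motivates our estimates. For a wave packet with covector $\xi_0$, the term $J\times v$ acts, modulo gradients, only through $J\cdot\xi_0$. If $B_0\cdot\xi_0\ne0$, fast Alfv\'en oscillations average this term out. If $B_0\cdot\xi_0=0$, then $J\cdot\xi_0$ involves only the component of $j$ perpendicular to $B$.
\end{remark}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Setup}

Denote $A(t)=\|\na u(t)\|_\infty$. Let $\delta>0$ be a small absolute constant, to be fixed in Section \ref{sec:proofcur}. By \eqref{eq:crit}, we can shift the initial time so that $\int_0^TA\,dt\le\delta$. We define $\Phi$ and $B_0$ from this new initial time, and set
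\[
E_0=1+(\|u\|^2+\|B\|^2)^{1/2},\qquad \mu_0=\delta^{-1}\big(E_0+\|B_0\|_{W^{4,\infty}}\big).
\]
Gr\"onwall's inequality gives, for $t<T$ and $|s|\le4/\mu_0$,
\begin{equation}\label{eq:near}
|F^{\pm1}-\mathrm{Id}|+|(\na g_s)^{\pm1}-\mathrm{Id}|\les\delta,\qquad \|e^{sL}W\|_\infty\le2\|W\|_\infty .
\end{equation}
Our goal is to bound
\[
Y(t)=e+\|u\|_{H^3}+\|B\|_{H^3}+\|\na^3\Phi\| .
\]
Fix $[t_*,t^*]\subset[0,T)$ and a number $K\ge C\max_{[t_*,t^*]}\log Y$ with $C$ large. Then $K\ge e$, and by \eqref{eq:log} we have on this interval
\begin{equation}\label{eq:K}
\|\na w\|_\infty\le K\max(\mu_0,\|\na w\|_{\BMO}),\qquad w=u,\,B .
\end{equation}

\begin{definition}
Let $\kappa=\delta/(K\log K)$. An interval $I=[t_0,t_1]\subset[t_*,t^*]$ of length $h>0$ is \emph{short} if $\int_I(A+\mu_0)\,dt\le\kappa$. In particular, $1/h\ge\mu_0$. For $\ell\ge\mu_0$, the solution is \emph{$\ell$-balanced} at time $t$ if
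\[
\|\na B(t)\|_{\BMO}\le\ell,\qquad \|\Omega(t)\|_\infty\le\ell,\qquad \sup_{|s|\le1/\ell}\|e^{sL}J(t)-J(t)\|_\infty\le\ell .
\]
\end{definition}

\subsection{Properties of the solution on short intervals}

\begin{prop}\label{prop:cur}
Let $I=[t_0,t_1]$ be a short interval of length $h$, and let $t,t'\in I$.

(a) We have $\|\na B(t)\|_{\BMO}\le1/h$, and $\|\Omega(t)\|_\infty+\|e^{sL}J(t)-J(t')\|_\infty\les1/h$ for $|s|\le h$.

(b) For all smooth divergence-free fields $\zeta,\varphi$, we have
\[
|\la J(t)\times\zeta,\varphi\ra|\le\big(\tfrac14\|L\zeta\|+Ch^{-1}\|\zeta\|\big)\|\varphi\| .
\]

(c) There is an absolute constant $C_0\ge1$ such that, if the solution is $\ell$-balanced at $t_0$, then it is $C_0\min(\ell,1/h)$-balanced on $I$.
\end{prop}

\begin{prop}\label{prop:lin}
Let $(v,N)$ be a smooth solution of \eqref{eq:amp} on a short interval $I=[t_0,t_1]$. For $t\in I$, we have
\[
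\|v(t)\|+\|\PP N(t)\|\les\|v(t_0)\|+\|\PP N(t_0)\|+\int_{t_0}^t(\|f\|+\|g\|)\,dt' .
\]
\end{prop}

\subsection{The $H^3$ estimate}

For $\ell\ge\mu_0$, we define the energy
\[
\cE_\ell=E_0+\|\na^3\PP m\|+\|\na^3\PP n\|+\ell\|\na^3\Phi\|+K\ell\|\na^2\Phi\|_4^2 .
\]

\begin{prop}\label{prop:step}
Let $I=[t_0,t_1]$ be short. Suppose that the solution is $\ell$-balanced on $I$, with $\ell h\le C_0$. Then $\cE_\ell(t)\les\cE_\ell(t_0)$ and $Y(t)\les K\cE_\ell(t)$ for $t\in I$.
\end{prop}

\begin{proof}
Write $\cE=\cE_\ell$ and $\gamma(t)=\ell+KA(t)$. Then $\int_I\gamma\,dt\les1$. By \eqref{eq:K} and \eqref{eq:cz}, we have $\|\na B\|_\infty+A\les K\ell$. The quantity $\mathcal N$ in Lemma \ref{lem:comp} satisfies $\mathcal N\les\cE/\ell$. Part (b) of that lemma gives
\begin{equation}\label{eq:third}
\|\na^3u\|+\|\na^3U\|\les(1+A/\ell)\cE,\qquad \|\na^3B\|+\|\na^3b\|\les K\cE .
\end{equation}
In particular, $Y\les K\cE$. We claim that
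\begin{equation}\label{eq:second}
\|\na^2\Phi\|_4\le\Big(\frac{\cE}{K\ell}\Big)^{1/2},\qquad
\|\na^2U\|_4\les\gamma\Big(\frac{\cE}{K\ell}\Big)^{1/2},\qquad
\|\na^2b\|_4\les(K\ell\cE)^{1/2}.
\end{equation}
The first bound follows from the definition of $\cE$. For the second, \eqref{eq:gn} gives $\|\na^2U\|_4^2\les A(1+A/\ell)\cE$, and $KA(\ell+A)\le\gamma^2$. For the third, we apply \eqref{eq:gn} in Eulerian variables, where the $\BMO$ bound is available:
\[
\|\na^2B\|_4^2\les\|\na B\|_{\BMO}\|\na^3B\|\les K\ell\cE .
\]
We then use $\|\na^2b\|_4\les\|\na^2B\|_4+K\ell\|\na^2\Phi\|_4$.

Fix a multi-index $\alpha$ with $|\alpha|=3$. Let $N=\pa^\alpha\PP n$, and let $v$ be the divergence-free field with $\Lambda v\equiv\pa^\alpha\PP m$. Then $\|v\|$ is comparable to $\|\pa^\alpha\PP m\|$. By Lemma \ref{lem:comp}(a) and \eqref{eq:second},
\begin{equation}\label{eq:good}
K\ell\,\|\pa^\alpha U-Fv\|\les\gamma\cE .
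\end{equation}
Since $\cL$ preserves gradients, applying $\pa^\alpha$ to \eqref{eq:mn} gives
\[
(\Lambda v)_t\equiv\cL N+[\pa^\alpha,\cL]\PP n,\qquad
N_t\equiv\cL(\Lambda v)+[\pa^\alpha,\cL]\PP m-2\pa^\alpha\big((\na b)^TU\big).
\]
The two commutators have $L^2$ norm $\les\mu_0\cE\le\gamma\cE$. Using the Leibniz rule and $(\na\pa^\alpha b)^TU\equiv-(\na U)^T\pa^\alpha b$, we get
\[
\pa^\alpha\big((\na b)^TU\big)\equiv(\na b)^TFv+(\na b)^T(\pa^\alpha U-Fv)+O\big(|\na^2b||\na^2U|+A|\na^3b|\big).
\]
By \eqref{eq:third}--\eqref{eq:good}, the last two terms have $L^2$ norm $\les\gamma\cE$. In view of \eqref{eq:cancel}, $(v,N)$ solves \eqref{eq:amp} with $\|f\|+\|g\|\les\gamma\cE$. Finally, $\Phi_t=U$, \eqref{eq:third} and \eqref{eq:second} give
\[
\frac{d}{dt}\big(\ell\|\na^3\Phi\|+K\ell\|\na^2\Phi\|_4^2\big)\les\gamma\cE .
\]
Applying Proposition \ref{prop:lin} and summing over $\alpha$, we obtain $\cE(t)\les\cE(t_0)+\int_{t_0}^t\gamma\cE\,dt'$. Gr\"onwall's inequality completes the proof.
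\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By the Sobolev embedding, the solution is $\ell_0$-balanced at $t_*$ with $\ell_0=\mu_0+CY(t_*)$. By \eqref{eq:gn} and \eqref{eq:near}, we have $\|\na^2\Phi\|_4^2\les\|\na^3\Phi\|$. Hence Lemma \ref{lem:comp}(b) gives $\cE_{\ell_0}(t_*)\les\mu_0KY(t_*)^2$.

Divide $[t_*,t^*]$ into consecutive short intervals $I_1,\dots,I_q$, with
\[
q\le1+\kappa^{-1}\int_{t_*}^{t^*}(A+\mu_0)\,dt .
\]
Define $\ell_i=C_0\min(\ell_{i-1},|I_i|^{-1})\ge\mu_0$. By Proposition \ref{prop:cur}(c) and induction, the solution is $\ell_i$-balanced on $I_i$. Moreover, $\ell_i|I_i|\le C_0$ and $\cE_{\ell_i}\le C_0\cE_{\ell_{i-1}}$. Applying Proposition \ref{prop:step} on each interval, we get $Y(t^*)\le C^{q+1}\mu_0K^2Y(t_*)^2$. Since $\delta$ is absolute, this yields
\begin{equation}\label{eq:osgood}
\log Y(t^*)\le2\log Y(t_*)+\log(C\mu_0K^2)+CK\log K\int_{t_*}^{t^*}(A+\mu_0)\,dt .
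\end{equation}

Suppose that $Y$ is unbounded on $[0,T)$. For large $k$, let $\tau_k$ be the first time at which $\log Y=4^k$. We apply \eqref{eq:osgood} on $[\tau_k,\tau_{k+1}]$ with $K=C4^{k+1}$. For all large $k$, we obtain
\[
\int_{\tau_k}^{\tau_{k+1}}(A+\mu_0)\,dt\gtrsim\frac1k .
\]
Summing over $k$ contradicts \eqref{eq:crit}. Thus $Y$ is bounded, and the solution extends beyond $T$. \qed

\section{Properties of the current}\label{sec:current}

In this section, we prove Proposition \ref{prop:cur}.

\subsection{Observing the current}

Let $I$ be a short interval of length $h$. Denote $\lambda=\sup_I\|\na B\|_\infty$ and $W_\pm=\Omega\pm J$. By \eqref{eq:wave}, $\pa_tW_\pm=\pm LW_\pm+O(A\lambda)$. Duhamel's formula and \eqref{eq:near} give
\begin{equation}\label{eq:duh}
W_\pm(t')=e^{\pm(t'-t)L}W_\pm(t)+O(\kappa\lambda),\qquad t,t'\in I .
\end{equation}

\begin{lem}\label{lem:obs}
For $t,t'\in I$ and $|s|\le h$, we have
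\[
\|\Omega(t)\|_\infty+\|e^{sL}J(t)-J(t')\|_\infty\les\eta,\qquad \eta:=\kappa(h^{-1}+\lambda).
\]
\end{lem}

\begin{proof}
Fix $t$. For $\tau\in I-t$, put $a(\tau)=A(t+\tau)+\kappa\lambda$, so that $\int a\,d\tau\le h\eta$. We have $W_++W_-=2\Omega=O(A)$ at time $t+\tau$. Therefore \eqref{eq:duh} implies
\begin{equation}\label{eq:obs}
e^{2\tau L}W_+(t)+W_-(t)=O(a(\tau)).
\end{equation}
Let $|s|\le h$. The set of $\tau$ such that both $\tau$ and $\tau+s/2$ lie in $I-t$ has length at least $h/2$. So it contains a point with $a(\tau)+a(\tau+s/2)\les\eta$. We subtract \eqref{eq:obs} at $\tau$ from \eqref{eq:obs} at $\tau+s/2$, and apply $e^{-2\tau L}$. This gives
\[
e^{sL}W_+(t)=W_+(t)+O(\eta).
\]
Applying this twice, we extend it to $|s|\le2h$. Then \eqref{eq:obs}, at a point where $a(\tau)\les\eta$, gives $W_-(t)=-W_+(t)+O(\eta)$. Hence $\Omega=O(\eta)$ and $J=W_++O(\eta)$ at every time in $I$. By \eqref{eq:duh}, we also have $W_+(t')=W_+(t)+O(\eta)$. The lemma follows.
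\end{proof}

\subsection{Fields with a nearly invariant current}

In this subsection, time is fixed. Let $B$ be a smooth divergence-free field on $D$, with $j=\curl B$. Let $\Psi_s$ be its flow, and write $L_BW=B\cdot\na W-W\cdot\na B$.

\begin{definition}
Let $\mu\ge1$, $K\ge e$ and $0<\e\le1/10$. The field $B$ is \emph{$(\mu,K,\e)$-admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] $d/2\le|B|\le2d$, for a function $d\le\mu/100$ with Lipschitz constant at most $\mu/100$.
\item[(A2)] $\|\na B\|_{\BMO}\le\mu$ and $\|\na B\|_\infty\le K\mu$.
\item[(A3)] $|\na\Psi_s-\mathrm{Id}|\le\e$ for $|s|\le1/\mu$.
\item[(A4)] $|j\circ\Psi_s-(\na\Psi_s)j|\le\e\mu/\log K$ for $|s|\le1/\mu$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:static}
If $B$ is $(\mu,K,\e)$-admissible, then
\begin{align}
|j\times B|&\les\mu|B|,\label{eq:perp}\\
\|\na B\|_{\BMO}&\le C_1\e^{1/2}\mu,\label{eq:improve}\\
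|\la j\times\zeta,\varphi\ra|&\le\big(\tfrac18\|L_B\zeta\|+C\mu\|\zeta\|\big)\|\varphi\|\label{eq:bilin}
\end{align}
for all smooth divergence-free $\zeta,\varphi$. The constants do not depend on $\mu$, $K$ or $\e$.
\end{prop}

\begin{proof}
\emph{Step 1. Local estimates.}
Let $r(x)=d(x)/\mu$. By (A1), $d$ and $r$ vary by at most ten percent on $Q(x,10r(x))$. Hence $\Psi_s(x)\in Q(x,3r(x))$ for $|s|\le1/\mu$.

Let $Q=Q(x,R)$. If $R\ge r(x)$, then $|B|\les\mu R$ on $Q$, and the divergence theorem gives $|(\na B)_Q|\les\mu$. By (A2), this mean changes by $O(\mu)$ when the radius is halved. The John--Nirenberg and Morrey inequalities then give, for every $R>0$,
\begin{equation}\label{eq:local}
(|\na B|^8)_Q^{1/8}+R^{-1}\osc_QB\les\mu\Big(1+\log^+\frac{r(x)}R\Big).
\end{equation}
On $\{d>0\}$, we decompose
\[
j=\sigma B+j_\perp,\qquad \sigma=j\cdot V,\qquad V=B/|B|^2 .
\]
Suppose that $R\le r=r(x)$, and write $d=d(x)$. By \eqref{eq:local},
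\[
\osc_QV\les d^{-2}\osc_QB\les d^{-1}(R/r)\log(er/R).
\]
On $Q$ we have $|\sigma-(j)_Q\cdot V(x)|\le|j-(j)_Q||V|+|(j)_Q|\osc_QV$. Since $(R/r)\log^2(er/R)\les1$, we obtain
\begin{equation}\label{eq:sigma}
\big(|\sigma-(\sigma)_Q|\big)_Q\les\frac\mu d,\qquad |(\sigma)_Q|\les\frac\mu d\log\frac{er}R .
\end{equation}

\smallskip
\emph{Step 2. Proof of \eqref{eq:perp}.}
Fix $x$ with $d=d(x)>0$. Put $r=r(x)$, $h=1/\mu$ and $\rho=r/K^2$. Let
\[
G=B\cdot\na B=j\times B+\tfrac12\na|B|^2 .
\]
We first estimate the mollification $G_\rho=k_\rho*G$ of Lemma \ref{lem:divcurl}. The field
\[
\bar j=h^{-1}\int_0^h(\na\Psi_s)^{-1}j\circ\Psi_s\,ds
\]
is divergence-free. By (A4), it satisfies
\[
|j-\bar j|\les\frac{\mu}{\log K},\qquad
|L_B\bar j|=h^{-1}\big|(\na\Psi_h)^{-1}j\circ\Psi_h-j\big|\les\mu^2 .
\]
Moreover, we have
\[
\dv G=\operatorname{tr}\big((\na B)^2\big),\qquad \curl G=\curl\big((j-\bar j)\times B\big)+L_B\bar j .
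\]
We apply Lemma \ref{lem:divcurl} on $Q(x',r)$ for $x'\in Q(x,3r)$. Using \eqref{eq:local}, we get
\[
|G_\rho(x')|\les\mu d+r\mu^2+\frac{\mu d}{\log K}\log\frac r\rho\les\mu d .
\]
Let $B_\rho=k_\rho*B$. By (A2), $|B-B_\rho|\les\rho K\mu$ and $|B\cdot\na B_\rho-G_\rho|\les\rho K^2\mu^2=\mu d$. Thus $|B\cdot\na B_\rho|\les\mu d$ on $Q(x,3r)$. Along the field line through $x$, we have
\[
G\circ\Psi_s=(B\cdot\na B_\rho)\circ\Psi_s+\pa_s\big((B-B_\rho)\circ\Psi_s\big).
\]
We integrate the last term by parts, using $|\pa_s\na\Psi_s|\les K\mu$. This gives
\begin{equation}\label{eq:tension}
\Big|\int_0^h(\na\Psi_s)^TG(\Psi_s(x))\,ds\Big|\les h\mu d+\rho K\mu(1+hK\mu)\les d .
\end{equation}
Next, $\pa_s\na\Psi_s=(\na B\circ\Psi_s)\na\Psi_s$ implies
\[
\pa_s\big((\na\Psi_s)^TB\circ\Psi_s\big)=(\na\Psi_s)^T(2G-j\times B)\circ\Psi_s .
\]
Since $B\circ\Psi_s=(\na\Psi_s)B$ and $\det\na\Psi_s=1$, (A4) gives, at the point $x$,
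\[
(\na\Psi_s)^T(j\times B)\circ\Psi_s=j\times B+O(\mu d).
\]
Integrating over $[0,h]$ and using \eqref{eq:tension}, we obtain $h|j\times B|(x)\les d$. This proves \eqref{eq:perp}. Equivalently, $|j_\perp|\les\mu$.

\smallskip
\emph{Step 3. Proof of \eqref{eq:improve}.}
Let $Q=Q(x,R)$ be any ball, and let $\theta$ be a scalar function with $|\theta|\le2$ and $(\theta)_Q=0$. For $0\le s\le h$, define the matrices
\[
M_0=(\na\Psi_s)_Q=\mathrm{Id}+O(\e),\qquad M_1=(\theta\na\Psi_s)_Q=O(\e).
\]
Let $S(s)$ be the mean of $\na B$ over the ball $Q(\Psi_s(x),2R)$, which contains $\Psi_s(Q)$. Let $H=\na B\circ\Psi_s-S$. Since $\Psi_s$ preserves volume, $(|H|)_Q\les\mu$. We have
\[
M_0'=SM_0+(H\na\Psi_s)_Q,\qquad M_1'=SM_1+(\theta H\na\Psi_s)_Q .
\]
The matrix $S$, which may be large, cancels in the quotient:
\[
(M_0^{-1}M_1)'=M_0^{-1}\Big[(\theta H\na\Psi_s)_Q-(H\na\Psi_s)_QM_0^{-1}M_1\Big]=(\theta\,\na B\circ\Psi_s)_Q+O(\e\mu).
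\]
We average over $s\in[0,h]$, take the antisymmetric part, and use (A4). This yields
\begin{equation}\label{eq:theta}
|(\theta j)_Q|\les\e\mu+\sup_{0\le s\le h}\big|\big(\theta(\na\Psi_s-\mathrm{Id})j\big)_Q\big| .
\end{equation}
If $R\ge\e r(x)$, the last term is $\les\e\log(e/\e)\mu$ by \eqref{eq:local}. If $R<\e r(x)$, we write
\[
(\na\Psi_s-\mathrm{Id})j=(\na\Psi_s-\mathrm{Id})\big((\sigma-(\sigma)_Q)B+j_\perp\big)+(\sigma)_Q\,(B\circ\Psi_s-B).
\]
The first part contributes $O(\e\mu)$, by \eqref{eq:sigma} and \eqref{eq:perp}. Since $\theta$ has mean zero, \eqref{eq:local} and \eqref{eq:sigma} bound the contribution of the second part by
\[
C|(\sigma)_Q|\Big(\osc_QB+\osc_{\Psi_s(Q)}B\Big)\les\mu\,\frac R{r(x)}\log^2\frac{er(x)}R\les\e^{1/2}\mu .
\]
In both cases, $|(\theta j)_Q|\les\e^{1/2}\mu$. We choose $\theta$ to be the sign of $j_i-(j_i)_Q$, minus its mean. This gives $\|j\|_{\BMO}\les\e^{1/2}\mu$, and \eqref{eq:improve} follows from \eqref{eq:cz}.

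\smallskip
\emph{Step 4. Proof of \eqref{eq:bilin}.}
We have $j=0$ almost everywhere on $\{B=0\}$. The contribution of $j_\perp$ is $\les\mu\|\zeta\|\|\varphi\|$. It remains to estimate
\[
\int_{\{d>0\}}\sigma\,E\cdot\varphi\,dx,\qquad E=B\times\zeta,\qquad \curl E=-L_B\zeta .
\]
Let $\nu\in(0,1/10)$. Choose a maximal family of disjoint balls $Q(x_k,\nu r(x_k)/5)$ in $D$, with $d(x_k)>0$. Put $\rho_k=\nu r(x_k)$ and $Q_k=Q(x_k,\rho_k)$. Since $r$ is $1/100$-Lipschitz, the balls $\frac12Q_k$ cover $\{d>0\}$, and the balls $2Q_k$ have bounded overlap. Let $\chi_k$ be a partition of unity on $\{d>0\}$, with $\chi_k$ supported in $Q_k$ and $|\na\chi_k|\les\rho_k^{-1}$. Write $d_k=d(x_k)$ and $c_\nu=\log(e/\nu)$. By \eqref{eq:sigma} and the John--Nirenberg inequality,
\begin{equation}\label{eq:sigloc}
\|\chi_k\sigma\|_{\BMO(\R^3)}\les c_\nu\frac{\mu}{d_k},\qquad
\|\sigma\|_{L^3(Q_k)}\les c_\nu\frac{\rho_k\mu}{d_k}=c_\nu\nu .
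\end{equation}
For the first bound, on a ball $Q$ of radius $R\le\rho_k$ meeting $Q_k$, the oscillation of $\chi_k$ contributes at most $C|(\sigma)_Q|R/\rho_k\les c_\nu\mu/d_k$. On larger balls, we use the mean of $|\sigma|$ over $Q_k$.

Denote by $\|\cdot\|_{(k)}$ the norm of $L^2(2Q_k)$. By \eqref{eq:pot}, on $2Q_k$ we can write $E=E_k+\na f_k$, where
\[
\|E_k\|_{L^6(2Q_k)}\les\|L_B\zeta\|_{(k)},\qquad \|\na f_k\|_{(k)}\les d_k\|\zeta\|_{(k)}+\rho_k\|L_B\zeta\|_{(k)} .
\]
H\"older's inequality and \eqref{eq:sigloc} give
\[
\Big|\int\chi_k\sigma E_k\cdot\varphi\Big|\les c_\nu\nu\|L_B\zeta\|_{(k)}\|\varphi\|_{(k)} .
\]
For the gradient part, let $\tilde\chi$ be a cutoff equal to $1$ on $Q_k$ and supported in $2Q_k$. Let $\psi$ be the vector potential of $\varphi$ on $2Q_k$ given by \eqref{eq:pot}. The fields $\curl(\tilde\chi\psi)$ and $\na\big(\tilde\chi(f_k-(f_k)_{2Q_k})\big)$ agree with $\varphi$ and $\na f_k$ on $Q_k$. Their $L^2(\R^3)$ norms are $\les\|\varphi\|_{(k)}$ and $\les\|\na f_k\|_{(k)}$, respectively. Hence \eqref{eq:clms} and \eqref{eq:sigloc} give
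\[
\Big|\int\chi_k\sigma\na f_k\cdot\varphi\Big|\les c_\nu\big(\mu\|\zeta\|_{(k)}+\nu\|L_B\zeta\|_{(k)}\big)\|\varphi\|_{(k)} .
\]
We sum over $k$ by the Cauchy--Schwarz inequality. Since $c_\nu\nu\to0$ as $\nu\to0$, a small absolute $\nu$ gives \eqref{eq:bilin}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cur}}\label{sec:proofcur}

Fix $\e\le1/10$ with $C_1\e^{1/2}\le1/2$. We take $\delta$ sufficiently small compared with $\e$.

\smallskip
\emph{Parts (a) and (b).}
Let $\mu=\max(1/h,\sup_I\|\na B\|_{\BMO})\ge\mu_0$. We claim that $B(t)$ is $(\mu,K,\e)$-admissible for each $t\in I$. Since $b=FB_0$, (A1) holds with $d=|B_0|\circ\Phi^{-1}$. Condition (A2) follows from \eqref{eq:K}. The flow of $B(t)$ is $\Psi_s=\Phi\circ g_s\circ\Phi^{-1}$, so (A3) follows from \eqref{eq:near}. Finally,
\[
\big(j\circ\Psi_s-(\na\Psi_s)j\big)\circ\Phi=(F\circ g_s)\,\na g_s\,(e^{sL}J-J).
\]
In Lemma \ref{lem:obs}, we have $\eta\le2\kappa K\mu=2\delta\mu/\log K$. Since $1/\mu\le h$, this gives (A4).

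By \eqref{eq:improve}, $\sup_I\|\na B\|_{\BMO}\le\mu/2$. This forces $\mu=1/h$, and (a) follows from Lemma \ref{lem:obs}.

For (b), we apply \eqref{eq:bilin} to the divergence-free fields $\zeta'=(F\zeta)\circ\Phi^{-1}$ and $\varphi'=(F\varphi)\circ\Phi^{-1}$. We have $L_B\zeta'=(FL\zeta)\circ\Phi^{-1}$ and $\la j\times\zeta',\varphi'\ra=\la J\times\zeta,\varphi\ra$. The $L^2$ norms change by factors $1+O(\delta)$, which proves (b).

\smallskip
\emph{Part (c).}
If $1/h\le\ell$, the result follows from (a). Suppose that $h<1/\ell$, and now let $\mu=\max(\ell,\sup_I\|\na B\|_{\BMO})$. Then $\lambda\le K\mu$ and $\kappa\lambda\le\delta\mu$. Since the solution is $\ell$-balanced at $t_0$, \eqref{eq:duh} gives $W_\pm(t)=\pm J(t_0)+O(\ell+\delta\mu)$. Therefore
\begin{equation}\label{eq:prop}
\|\Omega(t)\|_\infty+\|J(t)-J(t_0)\|_\infty\les\ell+\delta\mu .
\end{equation}
Using also $F(t)-F(t_0)=O(\kappa)$ and $J=O(\lambda)$, we get
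\[
j(t)\circ\Phi(t)=j(t_0)\circ\Phi(t_0)+O(\ell+\delta\mu).
\]
Composition with $\Phi^{\pm1}$ is bounded on $\BMO$, since these maps preserve volume and are $2$-Lipschitz. By \eqref{eq:cz}, we obtain $\mu\les\ell+\delta\mu$. Thus $\mu\les\ell$ for $\delta$ small. Together with \eqref{eq:prop} and the assumption at $t_0$, this shows that the solution is $C\ell$-balanced on $I$. \qed

\section{Linear stability of the amplitude system}\label{sec:linear}

In this section, we prove Proposition \ref{prop:lin}. We first replace the current by the time-independent field
\[
\bar J=h^{-1}\int_0^he^{sL}J(t_0)\,ds .
\]
By Proposition \ref{prop:cur}(a), we have on $I$
\begin{equation}\label{eq:Jbar}
\|J(t)-\bar J\|_\infty\les h^{-1},\qquad \|L\bar J\|_\infty=h^{-1}\|e^{hL}J(t_0)-J(t_0)\|_\infty\les h^{-2}.
\end{equation}
In particular, Proposition \ref{prop:cur}(b) holds with $\bar J$ in place of $J(t)$.

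Define the divergence-free field $\zeta(t)=\int_{t_0}^tv\,dt'$. Integrating the second equation in \eqref{eq:amp}, we get
\begin{equation}\label{eq:N}
N\equiv\Lambda L\zeta+\bar J\times\zeta+Z,
\end{equation}
where
\[
Z(t_0)=\PP N(t_0),\qquad Z_t=g+(J-\bar J)\times v-\Lambda_tL\zeta .
\]
Note that $|\Lambda_t|\les A$. We pair the first equation in \eqref{eq:amp} with $v$. Since $Lv$ is divergence-free, \eqref{eq:N} gives
\begin{equation}\label{eq:en1}
\frac12\frac d{dt}\la\Lambda v,v\ra=-\la\Lambda L\zeta+\bar J\times\zeta+Z,\,Lv\ra+\la f,v\ra-\frac12\la\Lambda_tv,v\ra .
\end{equation}
The term with $\bar J$ is a time derivative up to a small error. Indeed, $\dv B_0=0$ implies
\[
\la L\bar J\times\zeta,v\ra+\la\bar J\times L\zeta,v\ra+\la\bar J\times\zeta,Lv\ra=0 .
\]
Using $\zeta_t=v$ and $\la\bar J\times v,L\zeta\ra=-\la\bar J\times L\zeta,v\ra$, we obtain
\begin{equation}\label{eq:en2}
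\frac d{dt}\la\bar J\times\zeta,L\zeta\ra=2\la\bar J\times\zeta,Lv\ra+\la L\bar J\times\zeta,v\ra .
\end{equation}
Now we define
\[
\mathcal H=\la\Lambda v,v\ra+\la\Lambda L\zeta,L\zeta\ra+\la\bar J\times\zeta,L\zeta\ra+2\la Z,L\zeta\ra+C_2\big(h^{-2}\|\zeta\|^2+\|Z\|^2\big).
\]
We apply Proposition \ref{prop:cur}(b) with $\varphi=L\zeta$, and use $\Lambda=\mathrm{Id}+O(\delta)$. For a large absolute constant $C_2$, it follows that $\mathcal H$ is comparable to
\[
\|v\|^2+\|L\zeta\|^2+h^{-2}\|\zeta\|^2+\|Z\|^2 .
\]
From \eqref{eq:en1} and \eqref{eq:en2}, we compute
\begin{align*}
\mathcal H'={}&2\la f,v\ra-\la\Lambda_tv,v\ra+\la\Lambda_tL\zeta,L\zeta\ra+\la L\bar J\times\zeta,v\ra\\
&+2\la Z_t,L\zeta\ra+2C_2\big(h^{-2}\la\zeta,v\ra+\la Z,Z_t\ra\big).
\end{align*}
Thus, by \eqref{eq:Jbar},
\[
\mathcal H'\les(A+h^{-1})\mathcal H+(\|f\|+\|g\|)\mathcal H^{1/2}.
\]
We have $\int_I(A+h^{-1})\,dt\le2$ and $\zeta(t_0)=0$. Gr\"onwall's inequality bounds $\mathcal H^{1/2}(t)$ by the right side of the desired estimate. Finally, \eqref{eq:N} and Proposition \ref{prop:cur}(b) give $\|\PP N\|\les\mathcal H^{1/2}$. \qed

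\appendix
\section{Functional inequalities}

\subsection{Standard estimates}

For smooth fields on $D$, we use
\begin{align}
\|\na w\|_{\BMO}&\les\|\curl w\|_{\BMO}\qquad\text{if }\dv w=0,\label{eq:cz}\\
\|\na w\|_\infty&\les1+\|w\|+\|\na w\|_{\BMO}\log(e+\|w\|_{H^3}),\label{eq:log}\\
\|\na w\|_4^2&\les\|w\|_{\BMO}\|\na^2w\| .\label{eq:gn}
\end{align}
The first is the boundedness of the Riesz transforms on $\BMO$ \cite{Ste}. The second is from \cite{KT}, and the third is from \cite{MR}. On both domains, the last two follow from the Littlewood--Paley bound $\|\Delta_kw\|_\infty\les\|w\|_{\BMO}$. For \eqref{eq:log}, we apply it to the blocks of $\na w$ with $1\le2^k\le(e+\|w\|_{H^3})^2$, and use Bernstein's inequality for the others. For \eqref{eq:gn}, we sum $|\na\Delta_kw|\les\min(2^k\|w\|_{\BMO},2^{-k}\mathcal M\na^2w)$ over $k$, where $\mathcal M$ is the maximal operator.

The div-curl lemma \cite{CLMS} states that, on $\R^3$,
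\begin{equation}\label{eq:clms}
\Big|\int\beta\,\varphi\cdot\na f\,dx\Big|\les\|\beta\|_{\BMO}\|\varphi\|\|\na f\|
\qquad\text{if }\dv\varphi=0 .
\end{equation}
A divergence-free field $w\in L^2(Q)$ on a ball $Q$ of radius $R$ has a vector potential $\psi\in H^1(Q)$ \cite[Chapter I, Section 3]{GR}. By scaling and the Sobolev embedding, it can be chosen so that
\begin{equation}\label{eq:pot}
\curl\psi=w,\qquad R^{-1}\|\psi\|_{L^2(Q)}+\|\psi\|_{L^6(Q)}\les\|w\|_{L^2(Q)} .
\end{equation}

\subsection{A local elliptic estimate}

Let $k_\rho$ be a standard radial mollifier supported in $Q(0,\rho)$.

\begin{lem}\label{lem:divcurl}
Suppose that $G,E,H$ are smooth and $\curl G=\curl E+H$ on $Q=Q(x,r)$. For $\rho\le r/4$, we have
\[
|k_\rho*G(x)|\les(|G|)_Q+r(|\dv G|^4)_Q^{1/4}+r\|H\|_{L^\infty(Q)}+\|E\|_{L^\infty(Q)}\log\frac r\rho .
\]
\end{lem}

\begin{proof}
By scaling, we may take $x=0$ and $r=1$. Let $\Gamma$ be the fundamental solution of $\Delta$. Let $\chi\in C_c^\infty(Q)$ equal $1$ on $\frac12Q$, and put $\Gamma_\rho=\chi\,(k_\rho*\Gamma)$. Then $k_\rho=\Delta\Gamma_\rho+O(1)$, and
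\[
|\na\Gamma_\rho(y)|\les|y|^{-2}\in L^{4/3}(Q),\qquad |\na^2\Gamma_\rho(y)|\les(|y|+\rho)^{-3}.
\]
We multiply $\Delta G=\na\dv G-\curl H-\curl\curl E$ by $\Gamma_\rho$ and integrate by parts.
\end{proof}

\subsection{Composition with the flow map}

\begin{lem}\label{lem:comp}
Assume \eqref{eq:near}. Let $w$ be smooth and divergence-free. Denote
\[
W=w\circ\Phi,\qquad a=\|\na w\|_\infty,\qquad \mathcal N=\|\na^3\Phi\|+\|\na^2\Phi\|_4^2 .
\]

(a) Let $|\alpha|=3$, and let $v$ be the divergence-free field with $\Lambda v\equiv\pa^\alpha(F^TW)$. Then
\[
\|\pa^\alpha W-Fv\|\les a\mathcal N+\|\na^2\Phi\|_4\|\na^2W\|_4 .
\]

(b) The three quantities $\|\na^3w\|+a\mathcal N$, $\|\na^3W\|+a\mathcal N$ and $\|\na^3\PP(F^TW)\|+a\mathcal N$ are comparable.
\end{lem}

\begin{proof}
The field $v$ exists and is unique by the Lax--Milgram theorem. It is smooth by elliptic regularity, and $\|v\|$ is comparable to $\|\pa^\alpha\PP(F^TW)\|$. Let $H=F^{-1}$ and $z=H\pa^\alpha W$. Denote
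\[
\mathcal R=|\na^2\Phi||\na^2W|+a\big(|\na^3\Phi|+|\na^2\Phi|^2\big).
\]
The Leibniz rule and $(\na\pa^\alpha\Phi)^TW\equiv-(\na W)^T\pa^\alpha\Phi$ give $\Lambda(z-v)\equiv r_1$, with $r_1=O(\mathcal R)$.

Next, the Piola identity gives $\pa_iH_{ik}=0$, and $\dv w=0$ gives $H_{ik}\pa_iW_k=0$. Differentiating the latter, we obtain
\[
\dv z=-\sum_{0<\beta\le\alpha}\binom\alpha\beta\pa^\beta H_{ik}\,\pa_i\pa^{\alpha-\beta}W_k .
\]
For $|\beta|\le2$, the product equals $\pa_i(\pa^\beta H_{ik}\,\pa^{\alpha-\beta}W_k)$. For $\beta=\alpha=\beta'+e_l$, it equals
\[
\pa_l(\pa^{\beta'}H_{ik}\,\pa_iW_k)-\pa_i(\pa^{\beta'}H_{ik}\,\pa_lW_k).
\]
Hence $\dv z=\dv r_2$, with $r_2=O(\mathcal R)$. Pairing $\Lambda(z-v)\equiv r_1$ with the divergence-free field $z-v-r_2$, we get $\|z-v\|\les\|\mathcal R\|$. This proves (a).

By \eqref{eq:gn}, for any $\nu>0$ we have
\[
\|\na^2\Phi\|_4\|\na^2W\|_4\le\nu\|\na^3W\|+C\nu^{-1}a\mathcal N ,
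\]
and the same holds with $w$ in place of $W$. Together with (a), this compares the last two quantities in (b). The first two are compared in the same way, since by the chain rule
\[
\na^3W=(\na^3w\circ\Phi)[F,F,F]+O\big(|\na^2w\circ\Phi||\na^2\Phi|+a|\na^3\Phi|\big).\qedhere
\]
\end{proof}

\end{document}
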